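\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand\rk{\operatorname{rk}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\dv{\operatorname{div}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}

\title[Minimal submanifolds and the index]{On minimal submanifolds and the index of noncompact Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the noncompact real Grassmannian $SO^o_{p,q}/SO_pSO_q$, whose rank and index are equal to $p$, with $q$ large. We consider closed minimal submanifolds of codimension at most $p(p-1)/3$ in quotients of $M$. We prove that if their volume is small compared with that of the quotient, then around most of their points they are almost contained in a proper totally geodesic submanifold. We also classify the measure preserving actions of $SO^o_{p,q}$ for which the bottom of the spectrum is small.
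\end{abstract}

\maketitle

\section{Introduction}

The index $i(M)$ of an irreducible Riemannian symmetric space $M$ is the least codimension of a proper totally geodesic submanifold. It was introduced by Onishchik (\cite{On}). Berndt and Olmos proved in \cite{BO1} that $\rk(M)\le i(M)$, and asked for geometric descriptions of the spaces for which equality holds. Their examples include the Grassmannians
\[
M=G_p^*(\R^{p+q})=SO^o_{p,q}/SO_pSO_q,\qquad \rk(M)=i(M)=p\le q .
\]
The index of every irreducible symmetric space has since been determined (see \cite{BO2}).

These results say that a symmetric space of higher rank has few totally geodesic submanifolds of small codimension. Minimal submanifolds, in contrast, are locally abundant in every codimension. A global form of rigidity for them was found by Fr\k{a}czyk and Lowe (\cite{FL}). They showed that, for split simple groups, a closed minimal submanifold of a compact quotient $\Gamma\backslash M$ has volume at least a fixed multiple of $\vol(\Gamma\backslash M)$, provided that its codimension is at most a small multiple of the rank. In general such a bound must fail once the codimension reaches the index, because closed totally geodesic submanifolds, and the minimal submanifolds inside them, lift to finite covers of arbitrarily large degree.

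In this paper we show that for the Grassmannians this is, asymptotically, the only way in which the bound fails, up to a codimension which is quadratic in the rank. We say that a subspace of a tangent space of $M$ is \emph{$\gamma$-close} to a submanifold $\Sigma$ if, in the Grassmann bundle of $M$, its distance from some subspace of a tangent space of $\Sigma$ is at most $\gamma$. Our first main result is:

\begin{teo}\label{main}
There is an absolute constant $C_0$ with the following property. Let $M=G_p^*(\R^{p+q})$ and let $d$ be a positive integer with
\begin{equation}\label{range}
d\le \tfrac13\,p(p-1),\qquad q\ge C_0\max\{p,d\}.
\end{equation}
For every $\gamma>0$ there exists $\varepsilon=\varepsilon(p,q,\gamma)>0$ such that the following holds. Let $\Gamma$ be a torsion-free discrete subgroup of $SO^o_{p,q}$, and let $S$ be a closed immersed minimal submanifold of $\Gamma\backslash M$ of codimension $d$ with
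\[
\vol(S)\le\varepsilon\vol(\Gamma\backslash M).
\]
Denote by $\tilde S$ its preimage in $M$. Then, for all $x\in\tilde S$ lying over the complement of a subset of $S$ of volume at most $\gamma\vol(S)$, there is a totally geodesic submanifold $\Sigma\cong G_p^*(\R^{p+q-k})$ of $M$, with $1\le k\le d/p$, such that
\[
\vol\{z\in \tilde S\cap B_{1/\gamma}(x): T_z\tilde S\text{ is not $\gamma$-close to }\Sigma\}\le\gamma\vol(\tilde S\cap B_1(x)).
\]
The same is true for nonzero stationary integral varifolds with compact support.
\end{teo}

\noindent No bound on the curvature or on the multiplicity of $S$ is assumed, and $\varepsilon$ does not depend on $\Gamma$. The index separates three regimes.
\begin{itemize}
\item[(1)] If $d<i(M)$, there is no admissible $k$, and so $\vol(S)>\varepsilon\vol(\Gamma\backslash M)$ always.
\item[(2)] If $d=i(M)$, which is allowed for every $p\ge4$, minimal submanifolds of sublinear volume are asymptotically totally geodesic.
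\item[(3)] If $d>i(M)$, they are asymptotically contained in totally geodesic submanifolds whose codimension is a positive multiple of $i(M)$.
\end{itemize}
Statement (1) is of the same kind as the theorem in \cite{FL}; the main point of Theorem \ref{main} is (2) and (3). The conclusion is local and approximate. When $\Gamma$ is a lattice we do not prove that the submanifolds $\Sigma$ can be chosen to be closed in $\Gamma\backslash M$.

Our second main result, from which the first one is derived, concerns actions of $G=SO^o_{p,q}$. Let $G$ act on a standard Borel space $Y$ preserving a $\sigma$-finite measure, and let $K=SO_pSO_q$. The Laplacian of $M$ acts on $L^2(Y)^K$, and we denote by $\lambda(Y)$ the bottom of its spectrum. A negative definite subspace $N\subset\R^{p,q}$ of dimension $k$ determines a totally geodesic submanifold $\Sigma_N\cong G^*_p(\R^{p+q-k})$, consisting of the positive $p$-planes orthogonal to $N$. We put
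\[
\lambda_k=pk(q-1-k).
\]

\begin{teo}\label{actions}
Let $p\ge3$ and $q\ge10p$. Assume that the action on $Y$ is ergodic and that $\lambda(Y)<\min\{\lambda_{p-1},\,q^2/100\}$. Then:
\begin{itemize}
\item[\rm(1)] $\lambda(Y)=\lambda_k$ for an integer $k$ with $0\le k\le p-2$, and $\lambda(Y)$ is an isolated simple eigenvalue.
\item[\rm(2)] The eigenfunction determines an equivariant measurable map $y\mapsto N(y)$ from $Y$ to the negative definite $k$-planes. The set of all $y$ for which $\Sigma_{N(y)}$ meets a given unit ball has finite measure.
\end{itemize}
In other words, the action is induced from an action of the stabilizer of a negative definite $k$-plane which preserves a finite measure.
\end{teo}

\noindent For $Y=\Gamma\backslash G$, a gap above $0$ is known from the work of Corlette, Leuzinger and Quint on property (T) (\cite{Co}, \cite{Le}, \cite{Qu}). Edwards, Fr\k{a}czyk, Lee and Oh proved in \cite{EFLO} that a Zariski dense discrete subgroup of a simple group of higher rank has a square integrable ground state only if it is a lattice. Part (2) is related to their theorem and to the factor theorem of Nevo and Zimmer for stationary measures (\cite{NZ}). In Theorem \ref{actions} the existence of a ground state is part of the conclusion. It is also essential for us that $Y$ is arbitrary, since the group $\Gamma$ can disappear in a limit of minimal submanifolds.

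The proof rests on two Bochner type arguments. The first one exploits the defect in Kato's inequality to show that the lowest part of the spectrum satisfies a system of Hua type (compare \cite{JK}). The positivity argument behind the Wallach set (\cite{Wa}) then makes this part discrete. The second one is a divergence identity for Poisson integrals, in the tradition of Matsushima (\cite{Ma}) and Obata (\cite{Ob}). The idea of confronting minimal submanifolds with a spectral gap is taken from \cite{FL}, and the passage to unimodular limits follows \cite{AL} and \cite{AB}.

The paper is structured as follows. Section 2 contains the notation and some facts about spherical functions. We prove part (1) of Theorem \ref{actions} in Section 3 and part (2) in Section 4. In Section 5 we deduce Theorem \ref{main}.

\section{Preliminaries}

Throughout the paper $p\ge3$ and $q\ge10p$. We regard $M=G/K$ as the set of positive definite $p$-planes in $V=\R^{p,q}$, with base point $o$. Each $x\in M$ gives a splitting $V=V_+\oplus V_-$ and a Euclidean norm $|\cdot|_x$. We identify $T_xM$ with ${\rm Hom}(V_-,V_+)$, that is, with the $p\times q$ matrices, equipped with the Hilbert--Schmidt norm. The indices $i,j$ run from $1$ to $p$, and $\alpha,\beta$ from $1$ to $q$.

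In the Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, let $X_{i\alpha}$ be the standard orthonormal basis of $\mathfrak p$. The brackets $e_{ij}=[X_{i\alpha},X_{j\alpha}]$ and $e_{\alpha\beta}=[X_{i\alpha},X_{i\beta}]$ are the standard generators of $\mathfrak{so}_p$ and $\mathfrak{so}_q$, and $X_{i\alpha}$ commutes with $X_{j\beta}$ if $i\ne j$ and $\alpha\ne\beta$. The Ricci curvature of $M$ is $-(p+q-2)$.

For a symmetric bilinear form $A$ on $T_xM$ we define
\begin{gather*}
A^\tau_{i\alpha,j\beta}=A_{i\beta,j\alpha},\qquad A^-=\tfrac12(A-A^\tau),\\
(\tr'A)_{ij}=\sum_\alpha A_{i\alpha,j\alpha},\qquad(\tr''A)_{\alpha\beta}=\sum_iA_{i\alpha,i\beta}.
\end{gather*}

For an isotropic $j$-plane $L\subset V$, let $b_L(x)$ be the logarithm of the volume of a basis of $L$ with respect to $|\cdot|_x$, normalized by $b_L(o)=0$. This is a multiple of a Busemann function, with
\begin{equation}\label{jplane}
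|\nabla b_L|^2=j,\qquad\Delta b_L=j(p+q-1-j).
\end{equation}
If $j=p$, then at each point $x$ we can write $L=\{f-\xi^\top f:f\in V_+\}$, where $\xi\in T_xM$ satisfies $\xi\xi^\top=I$. Along the geodesic with initial vector $X$, the function $b_L-b_L(x)$ equals $\log\det(I+tX\xi^\top+\frac12t^2XX^\top)$ up to second order. Therefore
\begin{equation}\label{bus}
\nabla b_L=\xi,\qquad\Hess b_L=I-(\xi\otimes\xi)^\tau,\qquad\nabla_X\xi=X-\xi X^\top\xi .
\end{equation}

Let $G$ act on the right on $Y$, preserving a $\sigma$-finite measure. The enveloping algebra $U(\mathfrak g)$ acts on functions on $Y$, and on $G$, by $Xf(y)=\frac{d}{dt}|_{t=0}f(y\exp tX)$. A $K$-invariant function $f$ on $Y$ gives functions $f_y(gK)=f(yg)$ on $M$. We will use the operators
\[
\Delta=\sum X_{i\alpha}^2,\qquad Q_{ij}=\sum_\alpha X_{i\alpha}X_{j\alpha}-\frac{\delta_{ij}}{p}\Delta,\qquad D_{IJ}=\det(X_{i\alpha})_{i\in I,\alpha\in J},
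\]
where $|I|=|J|$. The determinant is unambiguous, because the factors in each of its monomials commute. By \eqref{bus}, for every isotropic $p$-plane $L$ we have
\begin{equation}\label{kernel}
\Delta e^{-sb_L}=-ps(q-1-s)e^{-sb_L},\qquad Q_{ij}e^{-sb_L}=0,\qquad(\Hess e^{-b_L})^-=0 .
\end{equation}
Let $\Phi_s$ be the average of $e^{-sb_L}$ over all $L$ with respect to the $K$-invariant probability measure. This is a spherical function. From now on $s$ and $k$ are related by $s=q-1-k$.

\begin{lema}\label{cayley}
Let $F$ be a positive function on $M$ with $(\Hess F)^-=0$. If $|I|=|J|=j$, then
\[
D_{IJ}F^s=s(s-1)\cdots(s-j+1)F^{s-j}\det(X_{i\alpha}F)_{i\in I,\alpha\in J}.
\]
\end{lema}

\begin{proof}
The assumption says that the minors $D_{I'J'}$ of size $2$ annihilate $F$. By Laplace expansion, so do all larger minors. By the chain rule, $D_{IJ}F^s$ is a sum, over matching partitions of $I$ and $J$ into blocks $I_l$ and $J_l$, of multiples of $\prod_lD_{I_lJ_l}F$. Only the partitions into single elements contribute.
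\end{proof}

\begin{lema}\label{wallach}
Let $v$ be a $K$-fixed unit vector in an irreducible unitary representation of $G$. Assume that $Q_{ij}v=0$ for all $i,j$, and that $\Delta v=-\lambda v$ with $\lambda<\lambda_{p-1}$. Then $\lambda=\lambda_k$ for an integer $k$ with $0\le k\le p-2$, and $\langle gv,v\rangle=\Phi_s(g)$. Moreover, the minors $D_{IJ}$ of size $k+1$ annihilate $v$ and $\Phi_s$.
\end{lema}

\begin{proof}
Let $\mathcal J$ be the left ideal generated by $\mathfrak k$, the $Q_{ij}$ and $\Delta+\lambda$. The $K$-invariant polynomials on $\mathfrak p$ are generated by the traces of the powers of $XX^\top$. So the symbol of a $K$-invariant operator of positive order is an equivariant combination of the entries of $XX^\top$. By induction on the order, every element of $U(\mathfrak g)^K$ is congruent to a constant modulo $\mathcal J$. Hence $\mathcal J$ annihilates at most one spherical function. By \eqref{kernel} we get $\Phi_s=\Phi_{q-1-s}$ for all $s$, and $\langle gv,v\rangle=\Phi_s(g)$, where $k\in[0,p-1)$ is the real number with $\lambda=\lambda_k$.

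For $1\le j\le p$ consider the $K$-invariant operator $\sum D_{IJ}^*D_{IJ}$, the sum being over $|I|=|J|=j$. Its eigenvalue on $\Phi_s$ is a polynomial in $s$ with leading term $(-1)^j\binom pjs^{2j}$, and is invariant under $s\mapsto q-1-s$. It vanishes for $s=0,\dots,j-1$ by Lemma \ref{cayley}. Therefore
\[
\sum\|D_{IJ}v\|^2=\binom pj\prod_{l=0}^{j-1}(s-l)(k-l).
\]
If $k$ is not an integer, the right hand side is negative for $j=\lfloor k\rfloor+2\le p$. So $k$ is an integer, and the right hand side vanishes for $j=k+1$.
\end{proof}

\begin{lema}\label{poisson}
Let $0\le k\le p-2$. Let $\varphi$ be a positive function on $M$ which is annihilated by every element of $U(\mathfrak g)$ that annihilates all the functions $e^{-sb_L}$, $\dim L=p$. Then $\varphi=\int e^{-sb_L}\,d\nu(L)$ for a finite positive measure $\nu$ on the set of isotropic $p$-planes.
\end{lema}

\begin{proof}
We have $\rho=(\frac{p+q}2-i)_i$, and $\Lambda=\rho-(k,\dots,k)$ lies in the positive Weyl chamber. For a full isotropic flag $c$, let $P(\cdot,c)$ be the Poisson kernel with exponent $\Lambda+\rho=(s+p+1-2i)_i$. We use two classical facts which hold for dominant $\Lambda$. First, every positive joint eigenfunction with parameter $\Lambda$ has the form $\int P(\cdot,c)\,d\nu'(c)$ with $\nu'\geq0$ (Furstenberg and Karpelevich, see \cite{GJT}). Second, every $K$-finite function of $c$ has the form $c\mapsto(DP(\cdot,c))(e)$ with $D\in U(\mathfrak g)$ (Kostant, \cite{Ko}).

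If $L$ is the $p$-plane of $c$, then $P(\cdot,c)$ is the product of $e^{-sb_L}$ and a harmonic Poisson kernel of $SL_p(\R)/SO_p$. So its average over the flags in $L$ is $e^{-sb_L}$. In particular $\varphi$ is a joint eigenfunction with parameter $\Lambda$; let $\nu'$ be its measure. Suppose that $(DP(\cdot,c))(e)$ has average zero over the flags in each $L$. Then $De^{-sb_L}$ vanishes at $e$ for all $L$, and hence everywhere by equivariance. Thus $D\varphi=0$, and our function has $\nu'$-integral zero. This shows that $\nu'$ is unchanged by averaging over the fibres of $c\mapsto L$, and the assertion follows.
\end{proof}

\section{The bottom of the spectrum}

In this section and the next one, $Y$ satisfies the assumptions of Theorem \ref{actions} and $\lambda=\lambda(Y)$. The following proposition expresses that the bundle $V_+$ is too strongly curved to admit sections whose energy is close to $\lambda$.

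\begin{prop}\label{kato}
If $f\in L^2(Y)^K$ lies in the spectral subspace of $-\Delta$ for the interval $[\lambda,\lambda+p]$, then $Q_{ij}f=0$ for all $i,j$.
\end{prop}

\begin{proof}
The vector $f$ is smooth, and $w=(Q_{ij}f)$ is a $K$-equivariant function on $Y$ with values in the traceless symmetric $p\times p$ matrices. Assume that $w\ne0$ and normalize it by $\|w\|=1$. On these matrices put $J_{ij}=[e_{ij},\cdot\,]$. These operators are skew, have norm at most $2$, and satisfy $\sum_{i<j}J_{ij}^2=-2p$. We write $\nabla w=(X_{i\alpha}w)$. The Casimir operator of $G$ is $\Delta-\sum_{i<j}e_{ij}^2-\sum_{\alpha<\beta}e_{\alpha\beta}^2$, and $w$ lies in the same spectral subspace for it as $f$. Hence
\[
\|\nabla w\|^2\le\lambda+3p .
\]
Consider the symmetric bilinear form $B(R,R')=\sum_{i,j,\alpha}\langle R_{i\alpha},J_{ij}R'_{j\alpha}\rangle$. Integration by parts gives
\begin{equation}\label{curv}
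\Big|\int B(\nabla w,\nabla w)\Big|=\Big|\sum_{i<j,\,\alpha}\int\langle w,J_{ij}[X_{i\alpha},X_{j\alpha}]w\rangle\Big|=2pq .
\end{equation}

Put $\hat w=w/|w|$ and $r=\nabla|w|$, and decompose orthogonally $\nabla w=r\otimes\hat w+R$. As $|w|$ is $K$-invariant, we have $\|r\|^2\ge\lambda$. Thus $\|R\|^2\le3p$ and $\|r\|^2\le\lambda+3p$. Since the $J_{ij}$ are skew, $B(r\otimes\hat w,r\otimes\hat w)=0$, and clearly $|B(R,R)|\le2p|R|^2$. For $a\in\R^p$ and the standard basis $e_j$ we have
\[
\sum_ia_iJ_{ij}\hat w=\big(a(\hat we_j)^\top+(\hat we_j)a^\top\big)-\big(e_j(\hat wa)^\top+(\hat wa)e_j^\top\big).
\]
The $\ell^2$-norm of this expression over $j$ is at most $(2+\sqrt{2p+2})|a|\le\sqrt{8p}\,|a|$. Therefore $|B(r\otimes\hat w,R)|\le\sqrt{8p}\,|r||R|$. Inserting these bounds into \eqref{curv} and dividing by $2p$, we obtain
\[
q\le\sqrt{24(\lambda+3p)}+3p .
\]
But $3p\le\frac3{10}q$ and $\lambda+3p\le q^2/50$, so the right hand side is smaller than $q$.
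\end{proof}

\begin{prop}\label{ground}
We have $\lambda=\lambda_k$ for an integer $k$ with $0\le k\le p-2$. It is a simple eigenvalue and the only point of the spectrum in $[\lambda,\lambda+p]$. The unit eigenfunction $\varphi$ can be taken positive, and has the following properties.
\begin{itemize}
\item[\rm(1)] For almost all $y$, the function $\varphi_y$ has the form $\int e^{-sb_L}\,d\nu_y(L)$ with $\nu_y\ge0$, and is annihilated by the minors $D_{IJ}$ of size $k+1$.
\item[\rm(2)] $\varphi\in L^{2+1/s}(Y)$.
\end{itemize}
\end{prop}

\begin{proof}
We decompose $L^2(Y)$ into irreducible representations. By Proposition \ref{kato} and Lemma \ref{wallach}, the part of the spectrum in $[\lambda,\lambda+p]$ which lies below $\lambda_{p-1}$ is contained in $\{\lambda_0,\dots,\lambda_{p-2}\}$. Hence $\lambda=\lambda_k$ is an isolated point of the spectrum, and so an eigenvalue. As $\lambda_{k+1}-\lambda_k>p$, there is no other spectrum in $[\lambda,\lambda+p]$. By ergodicity the heat semigroup is positivity improving, so the eigenvalue is simple and has a positive eigenfunction $\varphi$.

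By Lemma \ref{wallach}, $\langle g\varphi,\varphi\rangle=\Phi_s(g)$. If $D\in U(\mathfrak g)$ annihilates $\Phi_s$, then $\|D\varphi\|^2=(D^*D\Phi_s)(e)=0$. Since $U(\mathfrak g)$ has countable dimension, (1) follows from Lemmas \ref{wallach} and \ref{poisson}.

By (1) and \eqref{bus} we have $|\nabla\log\varphi|^2\le ps^2$. For $t>0$ put $\psi=\min\{\varphi,t\}^{1/2s}$ and $f=\varphi\psi$. The spectral gap gives
\[
p\big(\|f\|^2-\langle f,\varphi\rangle^2\big)\le\|\nabla f\|^2-\lambda\|f\|^2=\int\varphi^2|\nabla\psi|^2\le\frac p4\|f\|^2 .
\]
Choose $t_0$ with $\int_{\{\varphi>t_0\}}\varphi^2\le\frac14$. Then $\frac{\sqrt3}2\|f\|\le\langle f,\varphi\rangle\le t_0^{1/2s}+\frac12\|f\|$. So $\|f\|$ is bounded independently of $t$, which proves (2).
\end{proof}

This proves part (1) of Theorem \ref{actions}.

\section{Ground states and totally geodesic submanifolds}

We first consider an arbitrary Poisson integral
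\[
\varphi=e^{-su}=\int e^{-sb_L}\,d\nu(L)
\]
on $M$, where $\nu$ is a nonzero finite positive measure on the isotropic $p$-planes. At a point $x$, let $\E$ be the expectation with respect to the probability measure proportional to $e^{-sb_L(x)}d\nu(L)$. We regard $\xi=\nabla b_L$ as a random matrix and put
\[
Z=\nabla u=\E\xi,\qquad C=\E\big[(\xi-Z)\otimes(\xi-Z)\big],\qquad H=\Hess u .
\]
All covariant derivatives of $u$ of positive order are bounded independently of $\nu$. From \eqref{bus} we get
\begin{equation}\label{H}
H=I-(Z\otimes Z)^\tau-sC-C^\tau .
\end{equation}
Since $\xi\xi^\top=I$, we have $\tr'C=\tr'C^\tau=I-ZZ^\top$. Hence
\begin{equation}\label{trH}
\tr'H=kI+sZZ^\top,\qquad H^-=(Z\otimes Z)^--(s-1)C^- .
\end{equation}
We define the vector fields
\begin{gather*}
\Xi_1=|Z|^2Z-ZZ^\top Z,\qquad\Xi_2=2H^-(Z)-(\tr H)Z+(\tr'H)Z,\\
\Xi=\Xi_2+(s-1)\Xi_1+(p-1)kZ .
\end{gather*}
The main result of this section is the following pointwise identity.

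\begin{prop}\label{identity}
We have
\[
\dv\big(\varphi^{2+1/s}\,\Xi\big)=\varphi^{2+1/s}\Big(2(s-1)^2|C^-|^2+\frac{s^2-1}2\,\E\big|\xi Z^\top-Z\xi^\top\big|^2\Big).
\]
\end{prop}

\begin{proof}
For a vector field $W$ put $\delta W=\dv W-(2s+1)\langle W,Z\rangle$, so that the left hand side is $\varphi^{2+1/s}\delta\Xi$. We abbreviate
\[
\sigma_1=|Z|^2,\qquad\sigma_2=|ZZ^\top|^2,\qquad e=\sigma_1^2-\sigma_2,
\]
and, with $A=(\xi-Z)Z^\top$,
\[
c_1=C(Z,Z),\qquad c_2=C^\tau(Z,Z)=\E\tr(A^2),\qquad c_3=\E|A|^2 .
\]
From \eqref{H} and \eqref{trH} we obtain $\tr H=pk+s\sigma_1$ and
\begin{align*}
H(Z,Z)&=\sigma_1-\sigma_2-sc_1-c_2,\\
H^\tau(Z,Z)&=\sigma_1-\sigma_1^2-sc_2-c_1,\\
\langle\tr''H,Z^\top Z\rangle&=p\sigma_1-\sigma_2-(s+1)c_3,\\
2|H^-|^2&=e-2(s-1)(c_1-c_2)+2(s-1)^2|C^-|^2,\\
(\tr H)^2-|\tr'H|^2&=p(p-1)k^2+2(p-1)ks\sigma_1+s^2e .
\end{align*}
In particular,
\begin{equation}\label{d0}
\delta Z=pk-(s+1)\sigma_1 .
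\end{equation}

Next, $\langle\Xi_1,Z\rangle=e$ and
\begin{align*}
\dv(\sigma_1Z)&=2H(Z,Z)+\sigma_1\tr H,\\
\dv(ZZ^\top Z)&=\langle\tr''H,Z^\top Z\rangle+H^\tau(Z,Z)+\langle\tr'H,ZZ^\top\rangle .
\end{align*}
This gives
\begin{equation}\label{d1}
\delta\Xi_1=(p-1)(k-1)\sigma_1-se+(1-2s)c_1+(s-2)c_2+(s+1)c_3 .
\end{equation}

In $\dv\Xi_2$ the third derivatives of $u$ occur only through the two commutators
\begin{align*}
\sum Z_{j\beta}\,(\nabla_{i\alpha}\nabla_{j\beta}-\nabla_{j\beta}\nabla_{i\alpha})Z_{i\alpha}&=-(p+q-2)\sigma_1,\\
\sum Z_{j\beta}\,(\nabla_{i\beta}\nabla_{i\alpha}-\nabla_{i\alpha}\nabla_{i\beta})Z_{j\alpha}&=p(q-1)\sigma_1 .
\end{align*}
The first one is the Ricci curvature. For the second one, note that the curvature operator $R(X_{i\beta},X_{i\alpha})=-{\rm ad}(e_{\beta\alpha})$ maps $Z$ to a matrix whose $(j,\alpha)$-entry is $Z_{j\beta}$, if $\alpha\ne\beta$. Therefore
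\begin{align*}
\dv\Xi_2&=2|H^-|^2-(\tr H)^2+|\tr'H|^2+(p-1)(q-2)\sigma_1,\\
\langle\Xi_2,Z\rangle&=-(s-1)(e+c_1-c_2)-(p-1)k\sigma_1,
\end{align*}
and so
\begin{equation}\label{d2}
\begin{split}
\delta\Xi_2={}&2(s-1)^2|C^-|^2+(s-1)(2s-1)(c_1-c_2)+s(s-1)e\\
&+(p-1)(k+q-2)\sigma_1-p(p-1)k^2 .
\end{split}
\end{equation}
We now combine \eqref{d0}, \eqref{d1} and \eqref{d2}. As $q=s+k+1$, the constant terms and the terms in $\sigma_1$, $e$ and $c_1$ cancel, and we are left with
\[
\delta\Xi=2(s-1)^2|C^-|^2+(s^2-1)(c_3-c_2).
\]
Finally, $c_3-c_2=\frac12\E|A-A^\top|^2$ and $A-A^\top=\xi Z^\top-Z\xi^\top$.
\end{proof}

We next describe the case in which the right hand side vanishes.

\begin{lema}\label{equality}
Let $k$ be an integer with $0\le k\le p-2$. Assume that the minors $D_{IJ}$ of size $k+1$ annihilate $\varphi$, and that everywhere on $M$ we have
\begin{equation}\label{eq}
C^-=0,\qquad\xi Z^\top=Z\xi^\top\quad\text{for all }L\in\supp\nu .
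\end{equation}
Let $N$ be the orthogonal complement in $V$ of the span of the planes $L\in\supp\nu$. Then $N$ is negative semidefinite of dimension $k$. On a dense open subset of $M$ we have
\begin{equation}\label{graph}
N=\{g-Zg:g\in(\ker Z)^\perp\}.
\end{equation}
\end{lema}

\begin{proof}
By \eqref{trH}, the function $F=e^{-u}$ satisfies $(\Hess F)^-=(s-1)FC^-=0$. Applying Lemma \ref{cayley} to $\varphi=F^s$, we see that $Z$ has rank at most $k$. As $Z$ is real analytic, its rank takes its maximal value $r$ on a dense open set. We work at a point of this set. Note that now $H=I-(Z\otimes Z)^\tau-(s+1)C$.

Since $r<p$, there is a unit vector $f\in\ker Z^\top$. Put $\eta=\xi^\top f$. This is a unit vector with $\E\eta=0$, and \eqref{eq} shows that $\eta\in\ker Z$. As the rank of $Z$ is locally constant, the matrix $H(X)=\nabla_XZ$ maps $\ker Z$ into the image of $Z$. So, for every unit vector $g\in\ker Z$,
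\[
0=H(fg^\top,fg^\top)=1-(s+1)\,\E\langle\eta,g\rangle^2 .
\]
Summing over an orthonormal basis of $\ker Z$, we get $q-r=s+1$. Thus $r=k$, and $\E[\eta\eta^\top]$ is $1/(s+1)$ times the identity of $\ker Z$.

Let $h$ be a unit vector in the image of $Z$, let $g\in\ker Z$, and put $X=hg^\top$. We claim that $f^\top H(X)=0$. We have just seen that this row vanishes on $\ker Z$. For $g'\perp\ker Z$ we have $H(X,fg'^\top)=0$, because $XZ^\top=0$ and $f^\top\xi g'=0$ on $\supp\nu$. This proves the claim. We now differentiate $\xi Z^\top=Z\xi^\top$ in the direction $X$, using \eqref{bus}, and take the $(f,h)$-entry. The result is
\[
\langle\eta,g\rangle\,h^\top\xi Z^\top h=H(hg^\top,h\eta^\top).
\]
We put $g=\eta$ and take expectations. If $g$ runs through an orthonormal basis of $\ker Z$, and $\pi$ is the orthogonal projection onto $(\ker Z)^\perp$, this gives
\[
|Z^\top h|^2=\frac1{s+1}\sum_gH(hg^\top,hg^\top)=1-\sum_g\E(h^\top\xi g)^2=\E|\pi\xi^\top h|^2 .
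\]
But $Z^\top h$ is the mean of $\pi\xi^\top h$, so this random vector is constant. We also know that $\pi\xi^\top f=0$ for all $f\in\ker Z^\top$. Hence $\xi=Z$ on $(\ker Z)^\perp$ for all $L\in\supp\nu$.

A vector $v_++v_-$ is orthogonal to $L$ if and only if $v_+=-\xi v_-$. If $\xi v_-$ is independent of $L$, then $\langle\eta,v_-\rangle$ has variance zero, and so $v_-\perp\ker Z$. This proves \eqref{graph}. Since $|Zg|\le|g|$, the space $N$ is negative semidefinite.
\end{proof}

We can now prove part (2) of Theorem \ref{actions}. Let $\varphi$ be the eigenfunction from Proposition \ref{ground}. The vector field $\Xi$ defines a $K$-equivariant function $Y\to\mathfrak p$ which is bounded together with its derivatives. As $\varphi^{2+1/s}$ is integrable and the measure is invariant, the integral of $\dv(\varphi^{2+1/s}\Xi)$ over $Y$ vanishes. By Proposition \ref{identity}, Fubini's theorem and continuity, $\varphi_y$ satisfies \eqref{eq} for almost all $y$. Lemma \ref{equality} provides a subspace $N(y)$, and $N(yg)=g^{-1}N(y)$.

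The radical $L(y)$ of $N(y)$ is isotropic, and its dimension $j$ is constant by ergodicity. The vectors $\nabla b_{L(y)}(o)$ define a $K$-equivariant function $W:Y\to\mathfrak p$. By \eqref{jplane},
\[
j(p+q-1-j)=\int\varphi^2\dv W=-2\int\varphi\langle\nabla\varphi,W\rangle\le2\sqrt{j\lambda}.
\]
As $\lambda<q^2/100$, this forces $j=0$. So $N(y)$ is negative definite.

Formula \eqref{graph} now determines $Z$ on all of $M$ in terms of $N(y)$, and $Z$ vanishes on $\Sigma_{N(y)}$. The value of $\varphi_y$ on $\Sigma_{N(y)}$ is an invariant function of $y$, and hence a positive constant. Since $\nabla\log\varphi_y$ is bounded, $\varphi$ is bounded from below on the set where $\dist(o,\Sigma_{N(y)})\le1$. This set has finite measure because $\varphi\in L^2(Y)$. The proof of Theorem \ref{actions} is complete.

\section{Minimal submanifolds of small volume}

In this section we assume \eqref{range}, where $C_0\ge300$ will be fixed in Lemma \ref{energy}. Then
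\begin{equation}\label{room}
2.9\,dq<\min\{\lambda_{p-1},\,q^2/100\}.
\end{equation}
A varifold $S$ of codimension $d$ in $M$ is a Radon measure on the bundle of pairs $(z,\Pi)$, where $\Pi\subset T_zM$ has codimension $d$. We denote by $\mu_S$ its projection to $M$, and by $P_\Pi$ and $P_\Pi^\perp$ the orthogonal projections onto $\Pi$ and $\Pi^\perp$. The varifold is stationary if $\int\dv_\Pi W\,dS=0$ for all compactly supported vector fields $W$.

\subsection{Unimodular laws}
Fix $A$ larger than the volume entropy of $M$, and let $\omega$ be the multiple of $e^{-A\dist(o,\cdot)}$ with integral $1$. Put $m(S)=\int\omega\,d\mu_S$. Let $\mathcal V$ be the set of stationary varifolds of codimension $d$ with $0<m(S)<\infty$. We give it the topology of weak convergence of the finite measures $\omega S$, and let $G$ act by $Sg=g^{-1}S$. The function $\log m$ is Lipschitz along the orbits. Let $\mathcal V_1=\{m=1\}$.

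We call a probability measure $\mathbb P$ on $\mathcal V_1$ \emph{unimodular} if
\[
\int F(Sg)\,d\mathbb P=\int F(S)\,d\mathbb P
\]
for all $g\in G$ and all Borel functions $F\ge0$ on $\mathcal V$ which are homogeneous of degree $1$. Equivalently, the measure $\mathbb P\otimes t^{-2}dt$ on $\mathcal V=\mathcal V_1\times\R_+$ is $G$-invariant. In this case $G$ acts unitarily on the Hilbert space $\mathcal H$ of functions $f$ which are homogeneous of degree $\frac12$ and satisfy $\int|f|^2d\mathbb P<\infty$. We call $\mathbb P$ \emph{sparse} if $\mathcal H$ contains no nonzero invariant vector. Working up to scaling in this way allows the multiplicities to be unbounded.

For unimodular $\mathbb P$, the mean $\int S\,d\mathbb P$ is a $G$-invariant varifold. Its projection to $M$ is the Riemannian measure, by our normalization of $\omega$. Since $K$ acts irreducibly on $\mathfrak p$, the average of $P_\Pi^\perp$ at each point is $\frac d{pq}I$.

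\begin{lema}\label{energy}
If $C_0$ is large enough, then for every unimodular $\mathbb P$ there is a $K$-invariant unit vector $f\in\mathcal H$ with $\|\nabla f\|^2\le2.9\,dq$.
\end{lema}

\begin{proof}
We first construct a kernel. Realize $M$ as the set of $p\times q$ matrices $\zeta$ with operator norm $\|\zeta\|<1$. If $z=\exp(X)o$ and $X$ has singular values $t_1\ge\dots\ge t_p$, then those of $\zeta$ are $\tanh t_i$. The volume element is $\det(I-\zeta\zeta^\top)^{-(p+q)/2}d\zeta$. The function $\psi_0=\det(I-\zeta\zeta^\top)^q$ satisfies $|\nabla\psi_0|=2q|\zeta|\psi_0$.

The probability measure proportional to $\psi_0^2\,d\!\vol$ is the law of the $p\times q$ corner of a random matrix in $O_{4q+1}$. So the mean of $|\zeta|^2$ is at most $p/4$, and $\int|\nabla\psi_0|^2\le pq^2\int\psi_0^2$. This corner can be written as $(\mathsf G\mathsf G^\top)^{-1/2}\mathsf G'$, where $\mathsf G$ is a Gaussian $p\times(4q+1)$ matrix and $\mathsf G'$ consists of its first $q$ columns. The singular values of a Gaussian $p\times l$ matrix lie in $[\sqrt l-\sqrt p-t,\sqrt l+\sqrt p+t]$ with probability at least $1-2e^{-t^2/2}$ (\cite{DS}). Hence $\|\zeta\|\le0.503$ with probability tending to $1$ as $q/p\to\infty$.

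Cutting off and smoothing $\psi_0$, we obtain for large $C_0$ a smooth $K$-invariant function $\psi\ge0$ with
\[
\supp\psi\subset\{\|\zeta\|\le0.505\},\qquad\int\psi^2=1,\qquad\int|\nabla\psi|^2\le1.02\,pq^2 .
\]
For a unit vector $X\in\mathfrak p$, the Killing field $X^*$ satisfies
\[
|X^*|^2\le\cosh^2(2t_1)=\Big(\frac{1+\|\zeta\|^2}{1-\|\zeta\|^2}\Big)^2\le2.84\quad\text{on }\supp\psi .
\]

Put $f(S)=(\int\psi^2d\mu_S)^{1/2}$. This is a $K$-invariant unit vector in $\mathcal H$. We have $\dv_\Pi X^*=0$, so stationarity applied to $\psi^2X^*$ gives $\int\langle P_\Pi\nabla\psi^2,X^*\rangle\,dS=0$. Therefore
\[
X(f^2)=-\int\langle\nabla\psi^2,X^*\rangle\,dS=-2\int\psi\,\langle P_\Pi^\perp\nabla\psi,X^*\rangle\,dS .
\]
By the Cauchy--Schwarz inequality, $|\nabla f|^2\le2.84\int|P_\Pi^\perp\nabla\psi|^2dS$. Integrating with respect to $\mathbb P$, we get $\|\nabla f\|^2\le2.84\cdot\frac d{pq}\cdot1.02\,pq^2\le2.9\,dq$.
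\end{proof}

\begin{lema}\label{convex}
Let $v_1,\dots,v_k$ be an orthonormal basis of a negative definite subspace $N\ne\{0\}$, and let $U_N(z)=\log\sum|v_l|_z^2$. Then $U_N$ is convex and has bounded gradient. If $\Pi\subset T_zM$ has codimension $d$ and $\tr_\Pi\Hess U_N=0$, then $z\in\Sigma_N$ and $\Pi\subset T_z\Sigma_N$.
\end{lema}

\begin{proof}
We can assume that $z=o$. Along the geodesic with initial vector $X\in\mathfrak p$, the function $\theta=\sum|v_l|^2$ has derivatives $\theta'=-2\sum\langle Xv_l,v_l\rangle$ and $\theta''=4\sum|Xv_l|^2$. So $|\theta'|\le2|X|\theta$ and $\theta\theta''\ge\theta'^2$. Equality holds in the latter only if the $v_l$ are eigenvectors of $X$. An eigenvector with nonzero eigenvalue is isotropic, so the kernel of $\Hess U_N$ is $\{X:XN=0\}$. If $o\in\Sigma_N$, this is $T_o\Sigma_N$. Otherwise some $v_l$ has a nonzero component in $V_+$, and the kernel has codimension at least $q>d$.
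\end{proof}

The next result is the exact form of Theorem \ref{main}.

\begin{prop}\label{limit}
Let $\mathbb P$ be unimodular and sparse. Then for almost every $S$ there is a negative definite subspace $N$, with $1\le\dim N\le d/p$, such that $S$ is concentrated on planes tangent to $\Sigma_N$.
\end{prop}

\begin{proof}
The action of $G$ on $\mathcal V_1=\mathcal V/\R_+$ preserves the class of $\mathbb P$. Its ergodic components have the same Radon--Nikodym cocycle (\cite{GS}), so they are unimodular, and almost all of them are sparse. We can therefore assume that $\mathbb P$ is ergodic.

Consider $\mathcal V$ with the invariant measure $\mathbb P\otimes t^{-2}dt$. Let $f$ be as in Lemma \ref{energy} and let $\chi$ be a bump function on $\R$. As $l\to\infty$, the Rayleigh quotients of $f\cdot\chi(l^{-1}\log m)$ in $L^2(\mathcal V)$ converge to $\|\nabla f\|^2$. So $\lambda(\mathcal V)\le2.9\,dq$.

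Scaling commutes with $G$ and permutes the ergodic components of $\mathcal V$, and $G\times\R_+$ acts ergodically. Hence almost all components have the same bottom of the spectrum, namely $\lambda(\mathcal V)$. By \eqref{room}, Theorem \ref{actions} applies to them, with a common value of $k$. We obtain an equivariant map $S\mapsto N(S)$. It is invariant under scaling, because it is determined by the ground states of the components. If $k=0$, the components have finite measure. Then there is an invariant probability measure on $\mathcal V_1$ which is absolutely continuous with respect to $\mathbb P$, and the square root of its density gives an invariant vector in $\mathcal H$. So $k\ge1$.

Put $U=U_{N(S)}$. The functional
\[
W\mapsto\iint\langle W,P_\Pi\nabla U\rangle\,dS\,d\mathbb P
\]
on compactly supported vector fields is finite, since $\nabla U$ is bounded, and it is $G$-invariant by unimodularity. It is thus given by an invariant vector field on $M$, and so it vanishes. Let $\chi\ge0$ be a smooth function on $M$ with compact support. Stationarity applied to $\chi\nabla U$ gives
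\[
\iint\chi\,\tr_\Pi\Hess U\,dS\,d\mathbb P=-\iint\langle\nabla\chi,P_\Pi\nabla U\rangle\,dS\,d\mathbb P=0 .
\]
By Lemma \ref{convex}, almost every $S$ is concentrated on planes tangent to $\Sigma_{N(S)}$. As this submanifold has codimension $pk$, we also get $pk\le d$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume that the assertion fails for some $\gamma>0$. Then there are stationary integral varifolds $S_l$ in quotients $\Gamma_l\backslash M$ with $\vol(S_l)/\vol(\Gamma_l\backslash M)\to0$, such that the points at which the conclusion fails make up a fraction at least $\gamma$ of $S_l$. We call these points bad. We define unimodular probability measures $\mathbb P_l$ by
\[
\int F\,d\mathbb P_l=\frac1{\vol(S_l)}\int_{\Gamma_l\backslash G}F(g^{-1}\tilde S_l)\,dg
\]
for $F$ homogeneous of degree $1$. The $\mathbb P_l$-mean of the mass of $\omega S$ outside $B_R(o)$ equals $\tau(R)=\int_{M\setminus B_R(o)}\omega$, which tends to $0$ as $R\to\infty$. So the sequence $\mathbb P_l$ is tight. Stationarity is a closed condition, and we can assume that $\mathbb P_l\to\mathbb P$ on $\mathcal V_1$. The limit is unimodular, because $S\mapsto m(Sg)$ is bounded and continuous on $\mathcal V_1$.

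We claim that $\mathbb P$ is sparse. The functions
\[
f_l(g)=\big(m(g^{-1}\tilde S_l)/\vol(S_l)\big)^{1/2}
\]
are unit vectors in $L^2(\Gamma_l\backslash G)$, and their matrix coefficients converge to that of $\sqrt m\in\mathcal H$. By the monotonicity formula, $\tilde S_l$ has volume at least a fixed constant in every unit ball centred on it. Hence the $R$-neighbourhood of $S_l$ has volume at most $C_R\vol(S_l)$. The projection of $f_l$ onto the invariant vectors therefore has norm at most
\[
\big(C_R\vol(S_l)/\vol(\Gamma_l\backslash M)\big)^{1/2}+\tau(R)^{1/2},
\]
and so it tends to $0$. By property (T), there is a symmetric compactly supported probability measure on $G$ whose averaging operator $T$ has norm at most $\vartheta<1$ in all unitary representations without invariant vectors. In the limit we get $\langle T^{2j}\sqrt m,\sqrt m\rangle\le\vartheta^{2j}$ for all $j$. Thus $\sqrt m$ is orthogonal to the invariant vectors of $\mathcal H$. As $\sqrt m>0$, and the absolute value of an invariant vector is invariant, the claim follows.

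Proposition \ref{limit} now applies to $\mathbb P$. If $d<p$, this is already a contradiction. Otherwise, for each negative definite $N$ with $1\le\dim N\le d/p$, choose a continuous function $\chi_N$ on the Grassmann bundle, with values in $[0,1]$ and support over $B_{2+1/\gamma}(o)$, as follows. It vanishes on the planes tangent to $\Sigma_N$, and equals $1$ on the planes over $B_{1+1/\gamma}(o)$ which are not $\gamma$-close to $\Sigma_N$. The function
\[
F(S)=\inf_N\int\chi_N\,dS
\]
is homogeneous of degree $1$, bounded and upper semicontinuous on $\mathcal V_1$, and zero $\mathbb P$-almost everywhere. Hence $\int F\,d\mathbb P_l\to0$.

Let $S$ be a translate of $\tilde S_l$. If $B_{1/2}(o)$ contains a bad point $x$ of $S$, then
\[
F(S)\ge\gamma\,\mu_S(B_1(x))\ge\gamma\,\mu_S(B_{1/2}(o)).
\]
So the bad points in $B_{1/2}(o)$ always have volume at most $F(S)/\gamma$. Averaging over $\Gamma_l\backslash G$, we obtain
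\[
\gamma\vol(B_{1/2}(o))\le\gamma^{-1}\int F\,d\mathbb P_l\to0 .
\]
This contradiction finishes the proof of Theorem \ref{main}.

\begin{nota}
If $\Gamma\backslash M$ has infinite volume, no limit is needed and the conclusion is exact. The function in Lemma \ref{energy} shows that $\lambda(\Gamma\backslash G)\le2.9\,dq$. By Theorem \ref{actions}, $\Gamma$ preserves a proper totally geodesic submanifold $\Sigma_N$ and $\Gamma\backslash\Sigma_N$ has finite volume. The function $U_N$ descends to $\Gamma\backslash M$, and Lemma \ref{convex} shows that $S\subset\Gamma\backslash\Sigma_N$.
\end{nota}

\begin{nota}
Let $\Gamma$ be a torsion-free cocompact arithmetic group defined by a quadratic form, and let $N$ be rational. Then $\Sigma_N$ projects to a closed submanifold. Its stabilizer in $\Gamma$ is an intersection of subgroups of finite index, so this submanifold lifts to finite covers of arbitrarily large degree. Thus every value of $k$ in Theorem \ref{main} is realized, with $d=pk$.
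\end{nota}

Our results leave the following questions open.
\begin{itemize}
\item[1.] If $\Gamma$ is a lattice, can the submanifolds $\Sigma$ in Theorem \ref{main} be chosen to be closed in $\Gamma\backslash M$, with total volume bounded by a multiple of $\vol(S)$?
\item[2.] Does the analogue of Theorem \ref{main} hold for every irreducible symmetric space of higher rank, for all codimensions up to a fixed fraction of the dimension?
\end{itemize}

\begin{thebibliography}{EFLO}

\bibitem[AB]{AB} M.~Ab\'ert, I.~Biringer: Unimodular measures on the space of all Riemannian manifolds. \textit{Geom. Topol.} 26 (2022).

\bibitem[AL]{AL} D.~Aldous, R.~Lyons: Processes on unimodular random networks. \textit{Electron. J. Probab.} 12 (2007).

\bibitem[BO1]{BO1} J.~Berndt, C.~Olmos: On the index of symmetric spaces. \textit{J. Reine Angew. Math.} 737 (2018).

\bibitem[BO2]{BO2} J.~Berndt, C.~Olmos: The index conjecture for symmetric spaces. \textit{J. Reine Angew. Math.} 772 (2021).

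\bibitem[Co]{Co} K.~Corlette: Hausdorff dimensions of limit sets I. \textit{Invent. Math.} 102 (1990).

\bibitem[DS]{DS} K.~R.~Davidson, S.~J.~Szarek: Local operator theory, random matrices and Banach spaces. In: \textit{Handbook of the geometry of Banach spaces I}, North-Holland, 2001.

\bibitem[EFLO]{EFLO} S.~Edwards, M.~Fr\k{a}czyk, M.~Lee, H.~Oh: Infinite volume and atoms at the bottom of the spectrum. \textit{C. R. Math. Acad. Sci. Paris} 362 (2024).

\bibitem[FL]{FL} M.~Fr\k{a}czyk, B.~Lowe: Minimal submanifolds and waists of locally symmetric spaces. arXiv:2609.40200.

\bibitem[GJT]{GJT} Y.~Guivarc'h, L.~Ji, J.~C.~Taylor: \textit{Compactifications of symmetric spaces}. Birkh\"auser, 1998.

\bibitem[GS]{GS} G.~Greschonig, K.~Schmidt: Ergodic decomposition of quasi-invariant probability measures. \textit{Colloq. Math.} 84/85 (2000).

\bibitem[JK]{JK} K.~D.~Johnson, A.~Kor\'anyi: The Hua operators on bounded symmetric domains of tube type. \textit{Ann. of Math.} 111 (1980).

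\bibitem[Ko]{Ko} B.~Kostant: On the existence and irreducibility of certain series of representations. \textit{Bull. Amer. Math. Soc.} 75 (1969).

\bibitem[Le]{Le} E.~Leuzinger: Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces. \textit{Comment. Math. Helv.} 78 (2003).

\bibitem[Ma]{Ma} Y.~Matsushima: On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces. \textit{Ann. of Math.} 75 (1962).

\bibitem[NZ]{NZ} A.~Nevo, R.~J.~Zimmer: A structure theorem for actions of semisimple Lie groups. \textit{Ann. of Math.} 156 (2002).

\bibitem[Ob]{Ob} M.~Obata: The conjectures on conformal transformations of Riemannian manifolds. \textit{J. Differential Geom.} 6 (1971).

\bibitem[On]{On} A.~L.~Onishchik: Totally geodesic submanifolds of symmetric spaces (Russian). \textit{Geometric methods in problems of algebra and analysis} 2, Yaroslavl, 1980.

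\bibitem[Qu]{Qu} J.-F.~Quint: Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini. \textit{Travaux math\'ematiques} 14 (2003).

\bibitem[Wa]{Wa} N.~R.~Wallach: The analytic continuation of the discrete series I, II. \textit{Trans. Amer. Math. Soc.} 251 (1979).

\end{thebibliography}

\end{document}
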